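\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SxS}{(S^2\times S^2)}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}

\title[Exotic stabilized 4-manifolds]
{Exotic smooth structures on \\ the stabilizations of an arbitrary 4-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $M$ be any closed oriented smooth $4$-manifold. For all large $n$ such that $b_2^+(M)-b_1(M)+n$ is odd, we construct infinitely many irreducible symplectic and infinitely many irreducible nonsymplectic smooth structures on $M\#n\SxS$ and on $M\#n(\CP\#\CPb)$. Nothing is assumed about the fundamental group or the signature of $M$.
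\end{abstract}

\maketitle

\section{Introduction}

Closed $4$-manifolds are connected and oriented throughout, and $nM$ stands for the connected sum of $n$ copies of $M$. A smooth $4$-manifold is \emph{irreducible} if in each of its smooth connected sum decompositions one summand is homeomorphic to $S^4$. We use the following notion of Akhmedov and Park \cite{AP: zero}.

\begin{defn}
A closed topological $4$-manifold has the \emph{$\infty^2$-property} if its homeomorphism class contains infinitely many diffeomorphism types of irreducible symplectic $4$-manifolds, and also infinitely many diffeomorphism types of irreducible $4$-manifolds with no symplectic form.
\end{defn}

The main theorem of \cite{AP: zero} asserts this property for $n\SxS$ and $n(\CP\#\CPb)$ when $n\geq 3$ is odd. These manifolds are the stabilizations of $S^4$. We show that, for large $n$, one can start from any $4$-manifold instead.

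\begin{thm}\label{thm: main}
Let $M$ be a closed topological\/ $4$-manifold with zero Kirby--Siebenmann invariant. There is an integer $n_0$ such that\/ $M\#n\SxS$ and\/ $M\#n(\CP\#\CPb)$ have the $\infty^2$-property whenever $n\geq n_0$ and\/ $b_2^+(M)-b_1(M)+n$ is odd. The homeomorphisms involved can be taken to preserve orientations.
\end{thm}

The Kirby--Siebenmann condition is necessary for a smooth structure, and the parity condition is necessary for a symplectic form inducing the given orientation. Applied to both orientations of $M$, the theorem therefore determines exactly which large stabilizations of a closed $4$-manifold have the $\infty^2$-property. Here are two consequences.

\begin{cor}\label{cor: finite}
Fix a finite group $\pi$ and an integer $s$. Among the closed topological\/ $4$-manifolds with fundamental group $\pi$, signature $s$, odd\/ $b_2^+$ and zero Kirby--Siebenmann invariant, all but finitely many have the $\infty^2$-property.
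\end{cor}

\begin{cor}\label{cor: stable}
Every closed smooth\/ $4$-manifold $M$ is stably diffeomorphic to an irreducible symplectic\/ $4$-manifold $Z$ admitting a degree one map $Z\to M$ that induces an isomorphism of fundamental groups.
\end{cor}

For simply connected $M$, results of this kind go back to \cite{park: spin, AP: spin}, and in signature zero much better bounds than ours are known \cite{BH, baykur: small}. In particular, Baykur \cite{baykur: small} has proved the statement of \cite{AP: zero} by a different construction. (The argument in \cite{AP: zero} relies on a fundamental group calculation from \cite{AP: S2xS2}, about which see \cite{baykur: fake}. We do not use it.) For special groups, notably abelian and finite cyclic ones, see \cite{torres, LT, baykur: small}. Gompf \cite{gompf} and J.~Park \cite{park: group} realize every finitely presented group by symplectic $4$-manifolds, but do not prescribe the homeomorphism type, or even the image of the fundamental class in the homology of the group. Fine and Panov \cite{FP} showed in all even dimensions that every closed oriented manifold receives a map of some positive degree from a symplectic manifold.

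Theorem~\ref{thm: main} is proved in Sections~\ref{sec: model}--\ref{sec: irreducible}, and the corollaries in Section~\ref{sec: consequences}. We first replace $M$, up to bordism over its normal $1$-type and a change of signature, by a Lefschetz fibration. Sums along tori as in \cite{gompf} correct the fundamental group and the signature, Kreck's theorem \cite{kreck} identifies the result, and knot surgery \cite{FS} gives the infinite families. The usual irreducibility criterion \cite{kotschick} uses finite covers and assumes that the fundamental group is residually finite. We avoid this assumption by embedding compact pieces of infinite covers in closed Lefschetz fibrations.

\section{Model Lefschetz fibrations}
\label{sec: model}

The manifold $M$ in Theorem~\ref{thm: main} becomes smoothable after adding copies of $S^2\times S^2$ \cite[\S8.6]{FQ}, and $n(\CP\#\CPb)\cong\CP\#\CPb\#(n-1)\SxS$. So it suffices to treat $M\#n\SxS$ with $M$ smooth. Fix such an $M$ and put $\pi=\pi_1(M)$.

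Let $B\to B\SO$ be the normal $1$-type of $M$ (see \cite{kreck}). The stable normal bundle of $M$ lifts to a $2$-connected map $M\to B$. The universal cover of $B$ is $BG$, where $G=\Spin$ if the universal cover of $M$ is spin and $G=\SO$ otherwise. A connected $B$-manifold $X$ comes with a homomorphism $\pi_1(X)\to\pi$, and we call a connected subset of $X$ \emph{null} if its fundamental group has trivial image in $\pi$. On a null submanifold of codimension zero, the $B$-structure lifts to a $G$-structure.

For closed $4$-dimensional $B$-manifolds, write $X\sim X'$ if $[X]-[X']$ lies in the image of $\Omega_4^G\to\Omega_4(B)$. The signature identifies $\Omega_4^{\SO}$ with $\Z$ and $\Omega_4^{\Spin}$ with $16\Z$. Hence $X\sim X'$ and $\sigma(X)=\sigma(X')$ together imply $[X]=[X']$.

\begin{lem}\label{lem: replace}
Let $P$ be a compact null submanifold of codimension zero in a closed $B$-manifold $X$. If $P'$ is a compact $G$-manifold with $\partial P'=\partial P$ as $G$-manifolds, then $X'=(X\setminus\Int P)\cup P'$ is a $B$-manifold with $X'\sim X$.
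\end{lem}

\begin{proof}
The $B$-structures on the two pieces agree along $\partial P$, and $[X']-[X]$ is the class of the closed $G$-manifold $P'\cup -P$.
\end{proof}

Let $f:X\to\Sigma$ be a Lefschetz fibration over a closed surface. We allow several critical points in one fiber. A \emph{block} is an embedded product $A\times U\subset X$ of two one-holed tori, with $U\subset\Sigma$, on which $f$ is the projection. It is equipped with simple closed curves $\alpha,\beta\subset A$ meeting once and with two disjoint parallel nonseparating curves $x,x'\subset U$. The \emph{tori of the block} are the disjoint tori $\alpha\times x$ and $\beta\times x'$. For a compact surface $S$, we write $\Mod(S)$ for the mapping class group relative to $\partial S$. This group is perfect if $S$ is connected of genus at least three \cite[Theorem~5.1]{korkmaz}.

\begin{lem}\label{lem: model}
There are a closed $B$-manifold $X\sim M$, a Lefschetz fibration $f:X\to\Sigma$ with connected fiber $F$ of genus at least two and nonseparating vanishing cycles, and finitely many disjoint null blocks in $X$, with the following properties.
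\begin{itemize}
\item[(a)] For a disk $D\subset F$, there is a null product subbundle $D\times\Sigma\subset X$.
\item[(b)] The map $\pi_1(F)\to\pi$ is onto, and the fundamental groups of the tori of the blocks normally generate the kernel of $\pi_1(X)\to\pi$.
\item[(c)] Over a one-holed genus two surface $U_0\subset\Sigma$, the fibration is a product $F\times U_0$ extending $D\times U_0$. The monodromy over $\Sigma_0=\Sigma\setminus\Int U_0$ lies in the subgroup of\/ $\Mod(F\setminus\Int D)$ generated by Dehn twists about null curves.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: the fiber.}
By \cite[Theorem~5.1]{baykur: kahler}, we can write $M=X_+\cup X_-$, where $X_+$ and $-X_-$ are Lefschetz fibrations over the disk, with connected bounded fibers and homologically nontrivial vanishing cycles, that induce the same open book on the common boundary (compare \cite{EF}). Splitting off a neighborhood of the binding gives
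\[
M=X_0\cup(\partial F_0\times D^3).
\]
Here $X_0\to S^2$ is a fibration with regular fiber $F_0$ and with Lefschetz critical points of both signs, which restricts to the projection on $\partial X_0=\partial F_0\times S^2$. The map $\pi_1(F_0)\to\pi$ is onto.

Folding the double $F_0\cup -F_0$ onto $F_0$ gives a surjection from its fundamental group to $\pi$. Since $\pi$ is finitely presented, the kernel is normally generated by finitely many loops. Immerse them generically, so that each has a self-crossing and all self-crossings lie in $-F_0$. At each self-crossing, add a handle to the surface and lead one strand over it. Each loop becomes a simple closed curve that meets the belt circle of one of the handles exactly once, and a neighborhood of these two curves is a one-holed torus. Away from these curves, add five further handles to $-F_0$. Three of them make up a one-holed genus three surface $R$, and the others are one-holed tori $H_1$ and $H_2$.

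Let $F_1$ be the surface obtained from $-F_0$, and put $F=F_0\cup F_1$. Collapsing the handles and folding defines a retraction $r:F\to F_0$, and hence a surjection $\rho:\pi_1(F)\to\pi$. Let $A_1,\dots,A_k$ be the one-holed tori obtained from the loops, together with all the added handles other than $H_1$ and $H_2$. The $A_i$ may meet one another, but they miss $H_1\cup H_2$, and
\begin{equation}\label{eq: kernel}
\ker\rho=\langle\langle\,\pi_1(A_1),\dots,\pi_1(A_k),\pi_1(H_1),\pi_1(H_2)\,\rangle\rangle .
\end{equation}
Choose a disk $D\subset F_1$ disjoint from $R\cup H_1\cup H_2$.

The manifold $X_1=X_0\cup(F_1\times S^2)$ fibers over $S^2$ with fiber $F$. Its vanishing cycles are nonseparating, because $F_1$ is connected. Attaching $F_1\times D^3$ to $M\times[0,1]$ along $\partial F_0\times D^3\times\{1\}$ gives a bordism $Y$ from $M$ to $X_1$. As $Y\simeq M\cup_{\partial F_0}F_1$, the map $r$ induces a retraction $r:Y\to M$. The only obstruction to identifying the stable normal bundle of $Y$ with the pullback of that of $M$, relative to $M$, lies in $H^2(Y,M;\Z/2)=\Z/2$. It equals $\langle w_2(Y)-r^*w_2(M),[F]\rangle$. This is zero, since $F$ has trivial normal bundle and $r_*[F]=0$. Thus $Y$ is a $B$-bordism, and the $B$-structure on $X_1$ induces $\rho$ on $\pi_1(F)$.

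\emph{Step 2: trivial handles.}
Given a trivialization over a disk of regular values, we may replace the disk by a one-holed torus $U$ and its preimage by $F\times U$. We call this adding a \emph{trivial handle}. It is effected by attaching the product of $F$ with a $3$-dimensional $1$-handle. The $B$-structure over the disk is pulled back from $F$, so it extends over this product as a pullback from $F$. Hence the bordism class is unchanged, and $\{\mathrm{pt}\}\times U$ is null. We always use trivializations that extend the given one on $F_1$. Near the reference fiber $F$, add trivial handles $U_1,\dots,U_k$, and two more that make up $U_0$.

\emph{Step 3: the negative critical points.}
We trade each negative Dehn twist for positive twists and commutators, in the spirit of \cite{EKKOS}. Let $\Delta$ be a small disk around the image of a negative critical point, which we may assume is the only one in its fiber, and let $c$ be the vanishing cycle. Let $S$ be a regular neighborhood, in a fiber over $\partial\Delta$, of the union of $c$, $R$ and an arc joining them, chosen to miss $H_1\cup H_2\cup D$. Then $S$ is a null surface of genus three, and $c$ is parallel to one of its two boundary circles. The part of the fibration over $\Delta$ is the union of $(F\setminus\Int S)\times\Delta$ and a null piece $P_0\to\Delta$ with fiber $S$ and monodromy $t_c^{-1}$.

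If $G=\SO$, put $\Gamma=\Mod(S)$. If $G=\Spin$, then $P_0$ and $S$ are spin, and we let $\Gamma$ consist of the mapping classes that lift to automorphisms of the spin structure of $S$ equal to the identity near $\partial S$. This subgroup has finite index, since there are finitely many spin structures relative to the boundary. It contains $t_c^{-1}$, because the spin structure extends over $P_0$ and is a product near $\partial S\times\Delta$.

Let $d=[\Mod(S):\Gamma]$. The twist $t_c$ is central in $\Mod(S)$, so the transfer $H_1(\Mod(S))\to H_1(\Gamma)$ sends its class to the class of $t_c^d$. Since $H_1(\Mod(S))=0$, we get a relation
\begin{equation}\label{eq: relation}
t_c^{-1}=t_c^{\,d-1}[\phi_1,\psi_1]\cdots[\phi_h,\psi_h],
\qquad \phi_i,\psi_i\in\Gamma .
\end{equation}
Add $h$ trivial handles inside $\Delta$, respecting the above decomposition. This turns $P_0\to\Delta$ into a null piece $P\to\Delta_h$ over a one-holed surface of genus $h$. The right side of (\ref{eq: relation}) defines a Lefschetz fibration $P'\to\Delta_h$ with $d-1$ critical points, all positive, and with $\partial P'=\partial P$.

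Suppose that $G=\Spin$. Near $\partial S\times\Delta_h$, the spin structure of $P$ is the product of that of $S$ with one on $\Delta_h$. The lifts in the definition of $\Gamma$ are unique, so they too satisfy (\ref{eq: relation}). They give a spin structure on the vertical tangent bundle of $P'$ away from the singular fibers, and hence, using $\Delta_h$, a spin structure on this part of $P'$. It agrees with that of $P$ on the boundary. It extends over the neighborhoods of the singular fibers, since these are copies of $-P_0$.

For either $G$, Lemma~\ref{lem: replace} now lets us replace $P$ by $P'$. Doing so for each negative critical point produces a Lefschetz fibration $X\to\Sigma$ with $X\sim M$. It contains the null products $D\times\Sigma$, $H_1\times\Sigma$ and $H_2\times\Sigma$, so (a) holds. Vanishing cycles are null, and $\Mod(S)$ is generated by twists about curves in the null surface $S$, so (c) holds.

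\emph{Step 4: the blocks.}
Choose disjoint one-holed tori $V_1,\dots,V_g\subset\Sigma$ with planar complement, and standard curves $x_j,y_j\subset V_j$. Take as blocks the products $A_i\times U_i$, the products $H_1\times V_j$ equipped with $x_j$, and the products $H_2\times V_j$ equipped with $y_j$. They are disjoint and null. The group $\pi_1(X)$ is generated by the fiber and the section in (a). Killing the tori of the blocks kills all the $x_j$ and $y_j$ in the section, and it kills $\ker\rho$ by (\ref{eq: kernel}). The resulting group is therefore a quotient of $\pi_1(F)/\ker\rho$, and it still maps to $\pi$ compatibly with $\rho$. This proves (b).
\end{proof}

\begin{lem}\label{lem: symplectic}
Let $f:X'\to\Sigma$ be any closed Lefschetz fibration with connected fibers of genus at least two, containing finitely many disjoint blocks. Then $X'$ has a symplectic form that is positive on the tori of all the blocks.
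\end{lem}

\begin{proof}
By \cite[Theorem~10.2.18]{GS}, there is a symplectic form $\omega$ that is positive on the fibers. For each block $A\times U$, choose closed $1$-forms $\lambda$ and $\theta$, supported in $\Int A$ and $\Int U$, with $\lambda$ positive along $\alpha,\beta$ and $\theta$ positive along $x,x'$. Let $\eta$ be the sum of the forms $\lambda\wedge\theta$, extended by zero, and let $\omega_\Sigma$ be an area form. Consider $\omega+a\eta+bf^*\omega_\Sigma$. For large $a$ it is positive on the tori, whatever $b$ is. Its square is $(\omega+a\eta)^2+2b\,\omega\wedge f^*\omega_\Sigma$. This is positive outside the blocks for all $b\geq0$, and on the blocks for large $b$.
\end{proof}

\section{Exotic $M\#n\SxS$}
\label{sec: exotic}

All sums in this section are symplectic sums \cite{gompf} along tori of square zero. Both $e$ and $\sigma$ are additive, and a sum of minimal manifolds is minimal \cite{usher}. Changing the normal framing of a torus by a class in $H^1(T^2;\Z)$ changes the spin structure on $T^2\times D^2$ by its reduction modulo $2$. So when both tubular neighborhoods carry spin structures, we can and always will choose a gluing that matches them.

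By a \emph{nucleus} in a symplectic $4$-manifold we mean a copy $N$ of the regular neighborhood of a cusp fiber and a section in an elliptic $K3$ surface, one of whose regular fibers is symplectic. We only use fibers close to this one. Recall that $N$ is spin, has the intersection form of $S^2\times S^2$, and is bounded by a homology sphere. Both $N$ and the complement of a fiber in $N$ are simply connected.

\begin{lem}\label{lem: W}
For each integer $s$ there is a minimal symplectic\/ $4$-manifold $W$ of signature $s$ that contains a symplectic torus $T_W$ of square zero, such that $W\setminus T_W$ is simply connected and contains a nucleus and a class of odd square. If $s\in16\Z$, we may require $W$ to be spin in place of the last condition. In the spin case with $s=0$, we may take $e(W)$ to be any sufficiently large multiple of\/ $4$.
\end{lem}

\begin{proof}
We use four minimal symplectic manifolds, each containing a symplectic torus of square zero with simply connected complement. They are the $K3$ surface, with $(e,\sigma)=(24,-16)$; a spin manifold $W_+$ of positive signature \cite{park: spin, AP: spin}; Gompf's manifold $S_{1,1}$ of signature $-15$ (see \cite[\S5]{gompf} and \cite{ABBKP}); and a spin manifold $W_-$ with $(e,\sigma)=(100,-64)$. To build $W_-$, take the disjoint Lagrangian tori $a_1\times c_1$, $b_1\times c_2$, $a_2\times d_1$ and $b_2\times d_2$ formed from the standard curves in a product of two genus two surfaces. Make them symplectic by perturbing the form \cite[Lemma~1.6]{gompf}, and sum with a $K3$ surface along each. The $K3$ surface contains two disjoint nuclei for a suitable symplectic form \cite{GM, gompf}, and the unused ones supply the required torus.

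Now start with a $K3$ surface and sum with copies of these manifolds along parallel fibers of its first nucleus. Let $T_W$ be one more such fiber. Its complement is simply connected by van Kampen's theorem, and contains the second nucleus. Copies of $W_+$ and $K3$ realize every signature in $16\Z$. Allowing one or more copies of $S_{1,1}$ realizes every signature. The complement of the torus in $S_{1,1}$ contains a class of odd square, because its intersection form modulo the radical is unimodular of odd signature.

Finally, choose a collection of copies of $W_+$ and at least four copies of $K3$ with total signature zero. Its total Euler characteristic $e_0$ is divisible by $4$. Exchanging four copies of $K3$ for one $W_-$ gives total signature zero and total Euler characteristic $e_0+4$. Repeated use of these two collections proves the last assertion.
\end{proof}

Let $X$ be as in Lemma~\ref{lem: model}, with the form given by Lemma~\ref{lem: symplectic}. It is a relatively minimal Lefschetz fibration over a surface of positive genus, and hence is minimal \cite{stipsicz}. Sum $X$ with a $K3$ surface along every torus of every block, with one exception. Along the remaining torus, sum with a manifold $W$ from Lemma~\ref{lem: W}, of the spin kind if $G=\Spin$ and of the other kind if $G=\SO$. Call the result $Z_0$. Since $X\sim M$, we can choose $\sigma(W)$ so that $\sigma(Z_0)=\sigma(M)$.

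\begin{lem}\label{lem: stable}
There are $a,b\geq0$ and an orientation preserving diffeomorphism $Z_0\#a\SxS\cong M\#b\SxS$.
\end{lem}

\begin{proof}
The tori are null, so Lemma~\ref{lem: replace} makes $Z_0$ a $B$-manifold with $Z_0\sim M$. The signatures agree, so $[Z_0]=[M]$ in $\Omega_4(B)$. The pieces glued in are simply connected. Hence $\pi_1(Z_0)$ is obtained from $\pi_1(X)$ by killing the tori, and $\pi_1(Z_0)\to\pi$ is an isomorphism by Lemma~\ref{lem: model}(b). If $G=\Spin$, then $\pi_2(B)=0$. If $G=\SO$, then $\pi_2(B)=\Z/2$ is hit by the class of odd square in the simply connected manifold $W\setminus T_W$. Thus $Z_0\to B$ is $2$-connected. By Kreck's theorem \cite[Theorem~C]{kreck}, closed $4$-manifolds with bordant $2$-connected $B$-structures are stably diffeomorphic.
\end{proof}

Let $N\subset Z_0$ be the nucleus coming from $W$, and let $j\geq a$ be a large even integer. Take a spin manifold $W'$ as in Lemma~\ref{lem: W} with $\sigma(W')=0$ and $e(W')=2j$. Let $Z$ be the sum of $Z_0$ and $W'$ along a fiber of $N$. It is minimal and symplectic, and $b_2^\pm(Z)>1$. Let $T\subset Z$ be another fiber of $N$. For a knot $K\subset S^3$, let $Z_K$ be the result of knot surgery \cite{FS} along $T$.

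\begin{lem}\label{lem: homeo}
The manifold $Z_K$ is orientation preservingly homeomorphic to $M\#n\SxS$, where $n=j-a+b$. As $j$ varies, $n$ takes every sufficiently large value for which $b_2^+(M)-b_1(M)+n$ is odd.
\end{lem}

\begin{proof}
We obtain $Z_K$ from $Z_0$ by replacing $N$ with a manifold $N_K$. The complement of $T$ in the sum of $N$ and $W'$ is simply connected, so $N_K$ is simply connected. Knot surgery preserves the intersection form, so that of $N_K$ is even, of rank $2+2j$ and signature zero. Compact simply connected smooth $4$-manifolds with the same homology sphere boundary and isomorphic forms are homeomorphic relative to the boundary \cite{boyer}. Hence $N_K$ is homeomorphic to $N\#j\SxS$ relative to $\partial N$, and the first assertion follows from Lemma~\ref{lem: stable}. For the second, note that $b_2^+(M)-b_1(M)+b-a=b_2^+(Z_0)-b_1(Z_0)$ is odd, because $Z_0$ is symplectic.
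\end{proof}

For a closed $4$-manifold $Y$ with $b_2^+>1$, let $\SW_Y=\sum_{\mathfrak s}SW_Y(\mathfrak s)\,e^{c_1(\mathfrak s)}$, regarded as an element of the integral domain $\Z[H^2(Y;\Z)/\mathrm{torsion}]$. Let $\mathcal P_Y$ be the convex hull of its support. If $(Y,\omega)$ is symplectic, then by \cite{taubes: forms, taubes: more} its canonical class has coefficient $\pm1$ and is the unique point of $\mathcal P_Y$ at which the pairing with $[\omega]$ is largest. In particular it is a vertex. The knot surgery formula (see \cite{FS}, and \cite{taubes: tori} for arbitrary fundamental groups) reads
\begin{equation}\label{eq: knot}
\SW_{Z_K}=\pm\,\SW_Z\cdot\Delta_K(e^{2T}).
\end{equation}
Here $\Delta_K$ is the symmetrized Alexander polynomial, and we write $T$ also for its Poincar\'e dual, which has infinite order. If $\Delta_K$ has top degree $m$, it follows that
\begin{equation}\label{eq: polytope}
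\mathcal P_{Z_K}=\mathcal P_Z+[-2mT,2mT].
\end{equation}

Let $K$ be the $(2,2m+1)$ torus knot, $m\geq1$. It is fibered, so $Z_K$ is symplectic \cite{FS}. By (\ref{eq: polytope}), the number of lattice points in $\mathcal P_{Z_K}$ increases strictly with $m$.

Next let $K$ be the twist knot with $\Delta_K=-mt+(2m+1)-mt^{-1}$, $m\geq2$. A vertex coefficient of a product is a product of vertex coefficients of the factors. So the least absolute value of a vertex coefficient of $\SW_{Z_K}$ is $m$, and $Z_K$ has no symplectic form inducing its orientation.

Every $Z_K$ contains a sphere of square $-2$, in the nucleus of $W'$. Hence the Seiberg--Witten invariants of $-Z_K$ vanish. Thus $-Z_K$ is never symplectic, and there are no orientation reversing diffeomorphisms among the $Z_K$. We conclude that each of the two families consists of mutually nondiffeomorphic manifolds, and that the members of the second have no symplectic form at all.

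\section{Covering spaces and irreducibility}
\label{sec: irreducible}

Let $X$ be as in Lemma~\ref{lem: model}. Given any quotient $Q$ of $\pi$, let $\tilde X\to X$ be the corresponding regular covering. By Lemma~\ref{lem: model}(b), the fiber $\tilde F$ of $\tilde X\to\Sigma$ is connected.

\begin{lem}\label{lem: embed}
Every compact subset $C\subset\tilde X$ has a neighborhood that embeds, compatibly with the maps to $\Sigma$, in a closed Lefschetz fibration $X'\to\Sigma$ with connected fibers of genus at least two.
\end{lem}

\begin{proof}
If $Q$ is finite, take $X'=\tilde X$. Assume that $Q$ is infinite, and replace $C$ by a compact neighborhood.

By Lemma~\ref{lem: model}(c), the part of $X$ over $\Sigma_0$ is obtained from $F\times\Sigma_0$ by finitely many modifications with disjoint supports. Each support is the product of a null annulus in $F\setminus D$ with a neighborhood of an arc in $\Sigma_0$. Either the arc is proper and we reglue over it by a Dehn twist or its inverse, or it joins a critical value to $\partial\Sigma_0$ and we insert a Lefschetz critical point. Performing all the lifts of these modifications on $\tilde F\times\Sigma_0$ gives a $Q$-covering. It is the part of $\tilde X$ over $\Sigma_0$, because the two coverings agree over the fiber and over $D\times\Sigma_0$, which together generate the fundamental group. The part of $\tilde X$ over $U_0$ is $\tilde F\times U_0$.

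Choose a compact connected subsurface $L_0\subset\tilde F$ such that the part of $C$ over $U_0$ lies in $L_0\times U_0$, and such that every component $E$ of $\tilde F\setminus\Int L_0$ is noncompact. There are finitely many $E$, and each contains infinitely many lifts of $D$. Pick a lift $D_E\subset\Int E$ such that $D_E\times\Sigma$ misses $C$. Pick also a compact connected subsurface $L_E\subset E$ containing a neighborhood of $D_E\cup\partial E$, and put $L=L_0\cup\bigcup_E L_E$.

Over $\Sigma_0$, undo all the lifted modifications except the finitely many whose supports meet $C\cup(L\times\partial U_0)$. Choose a compact connected subsurface $L'\subset\tilde F$ so large that $(\tilde F\setminus\Int L')\times\Sigma_0$ misses this compact set, the remaining supports and all the $D_E\times\Sigma_0$. Remove $(\tilde F\setminus L')\times\Sigma_0$ and all the $\Int D_E\times\Sigma_0$. In their place glue in $V\times\Sigma_0$, where $V$ is a compact connected surface of genus at least three with boundary $\partial L'\cup\bigcup_E\partial D_E$. We obtain a Lefschetz fibration over $\Sigma_0$, with closed connected fiber $F'$, that contains the part of $C$ over $\Sigma_0$. It remains to extend it over $U_0$ so that it contains $L_0\times U_0$.

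Its monodromy $\phi$ along $\partial U_0$ can be taken to be the identity on $L_0$ and on the connected surface
\[
V'=V\cup\bigcup_E\,(L_E\setminus\Int D_E).
\]
So $\phi$ is supported in the closure $\Omega$ of $F'\setminus(L_0\cup V')$, all of whose boundary circles lie on $V'$. Join these circles, and the boundary of a one-holed genus three surface in $V$, by a tree of disjoint arcs in $V'$. Thickening the arcs encloses $\Omega$ in a connected surface $\Omega'\subset F'\setminus L_0$ of genus at least three with one boundary circle. Since $\Mod(\Omega')$ is perfect, we can write $\phi=z_1\cdots z_m$ with $z_i=[p_i,q_i]$ and $p_i,q_i\in\Mod(\Omega')$.

We now use the displacement trick of Burago, Ivanov and Polterovich \cite{BIP}. Increase the genus of $V$, away from $\Omega'$, until there is a diffeomorphism $g$ supported in $F'\setminus L_0$ for which $\Omega',g(\Omega'),\dots,g^m(\Omega')$ are disjoint. For $y\in\Mod(\Omega')$ write $y^{(i)}=g^iyg^{-i}$. Elements with different superscripts in $\{0,\dots,m\}$ commute. Put $u=\prod_{i=0}^{m-1}(z_{i+1}\cdots z_m)^{(i)}$. Then $[u,g]=ugu^{-1}g^{-1}=\phi\prod_{i=1}^m(z_i^{-1})^{(i)}$, so
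\[
\phi=[u,g]\,\Big[\prod_{i=1}^m p_i^{(i)},\ \prod_{i=1}^m q_i^{(i)}\Big]
\quad\text{in }\Mod(F'\setminus\Int L_0).
\]
Since $U_0$ has genus two, this relation defines the required extension.
\end{proof}

\begin{lem}\label{lem: irreducible}
Every $Z_K$ in the two families of Section~\ref{sec: exotic} is irreducible.
\end{lem}

\begin{proof}
Suppose that $Z_K=Y_1\#Y_2$. The Seiberg--Witten invariants vanish on a connected sum of two manifolds with $b_2^+>0$. So we may assume that $b_2^+(Y_2)=0$, and then $b_2^+(Y_1)>1$.

Suppose first that $Q=\pi_1(Y_2)$ is nontrivial. It is a quotient of $\pi_1(Z_K)=\pi$, and the corresponding covering $\tilde Z_K$ contains two disjoint copies of $Y_1$ minus an open ball. The blocks of $X$ are null, and the pieces glued in along their tori are simply connected. Hence $\tilde Z_K$ is obtained from $\tilde X$ by repeating our sums and knot surgery in every lift of the relevant blocks. The two copies of the punctured $Y_1$ lie in the part of $\tilde Z_K$ that arises from a compact set $C\subset\tilde X$. We may assume that $C$ contains each lifted block that it meets.

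Embed $C$ in $X'$ by Lemma~\ref{lem: embed}, and perform the same sums and knot surgeries in the finitely many blocks contained in $C$. This gives a closed manifold $Z'$. By Lemma~\ref{lem: symplectic}, it is obtained from a symplectic manifold by knot surgeries along disjoint symplectic tori. So $\SW_{Z'}\neq0$ by the knot surgery formula. But $Z'$ is of the form $Y_1\#Y_1\#Y_3$, which is a contradiction.

Thus $Y_2$ is simply connected. To show that $b_2(Y_2)=0$ we adapt the argument of \cite{kotschick}. Suppose that $b_2(Y_2)>0$. The form of $Y_2$ is diagonal \cite{donaldson}, so there is a class $\epsilon\in H^2(Y_2;\Z)$ of square $-1$. The general blow-up formula \cite[\S14.1]{froyshov} says that $SW_{Z_K}(\mathfrak s_1\#\mathfrak s_2)=SW_{Y_1}(\mathfrak s_1)$ whenever the moduli space of $\mathfrak s_1\#\mathfrak s_2$ has nonnegative dimension. On the other hand, $Z$ has simple type \cite{taubes: gr}, and its basic classes are orthogonal to $T$ by the adjunction inequality. So by (\ref{eq: knot}), all classes in the support of $\SW_{Z_K}$ have the same square. These two facts imply that every class in this support pairs with $\epsilon$ to $\pm1$, and that the support is invariant under reflection in $\epsilon$.

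By (\ref{eq: polytope}), the polytope $\mathcal P_{Z_K}$ contains a translate of $[-2T,2T]$, so $T\cdot\epsilon=0$. Cancelling the segment in (\ref{eq: polytope}), we see that $\mathcal P_Z$ is invariant under the reflection too. The canonical class $\kappa$ of $Z$ is a characteristic class lying in $\mathcal P_Z\subset\mathcal P_{Z_K}$, so we may choose the sign of $\epsilon$ to make $\kappa\cdot\epsilon=-1$. Reflecting the vertex $-\kappa$ shows that $-\kappa+2\epsilon$ is a vertex of $\mathcal P_Z$, and hence lies in the support of $\SW_Z$. By \cite{taubes: gr}, modulo torsion $\epsilon$ is then dual to a union of disjoint embedded symplectic surfaces in $Z$, each having square equal to its genus minus one. Since $\epsilon^2=-1$, one of them is a sphere of square $-1$. This contradicts the minimality of $Z$.

Hence $Y_2$ is a homotopy sphere, and it is homeomorphic to $S^4$ by Freedman's theorem \cite{FQ}.
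\end{proof}

Together with Section~\ref{sec: exotic}, this proves Theorem~\ref{thm: main}.

\section{Consequences}
\label{sec: consequences}

\begin{proof}[Proof of Corollary~\ref{cor: finite}]
A finite group $\pi$ occurs in only finitely many normal $1$-types $B$. For each of them, the signature $\Omega_4(B)\to\Z$ has finite kernel by the Atiyah--Hirzebruch spectral sequence. By stable smoothing and Kreck's theorem, the manifolds in question therefore fall into finitely many stable homeomorphism classes. Fix a member $M_0$ of one class. If $M$ is another member with $e(M)>e(M_0)$, then $M$ is homeomorphic to $M_0\#n\SxS$, where $2n=e(M)-e(M_0)$, by the cancellation theorem of Hambleton and Kreck \cite[Theorem~B]{HK: cancel}. So Theorem~\ref{thm: main} applies once $e(M)$ is large. Finally, there are only finitely many homeomorphism types with a given finite fundamental group and a given Euler characteristic \cite{HK: finite}.
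\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: stable}]
Take an irreducible symplectic manifold homeomorphic to $M\#n\SxS$, and compose the homeomorphism with the map that collapses the added summands. Homeomorphic closed oriented smooth $4$-manifolds have the same normal $1$-type and are stably diffeomorphic \cite{gompf: stable}.
\end{proof}

\begin{rmk}
If we give up irreducibility and symplectic forms, part of the other parity is also covered. Suppose that $M$ is smooth with $b_1(M)=0$. Then $M\#n\SxS$ has infinitely many smooth structures for all large $n$ such that $b=b_2^+(M)+n$ is not divisible by $8$.

To see this for even $b$, fix a symplectic manifold $Y$ homeomorphic to $l\SxS$ with $l\equiv3\pmod4$. Consider $Z_K\#Y$ if $b\equiv2\pmod4$, and $Z_K\#3Y$ if $b\equiv4\pmod8$. Here $K$ is the $(2,2m+1)$ torus knot, and $j$ is chosen so that the connected sum has $b_2^+=b$. In both cases $b_2^+(Z_K)\equiv3\pmod4$. By \cite[Proposition~4.5]{bauer}, the Bauer--Furuta invariant is nonzero on every sum of $\mathrm{spin}^c$ structures with odd Seiberg--Witten invariants. Reducing (\ref{eq: knot}) modulo $2$ gives two such sums whose Chern classes differ, modulo torsion, by $iT$ for some $i\geq4m$. On a fixed smooth manifold, only finitely many $\mathrm{spin}^c$ structures have nonzero Bauer--Furuta invariant. So infinitely many diffeomorphism types occur as $m$ grows.
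\end{rmk}

\begin{rmk}
The threshold $n_0$ has to depend on $M$, even in signature zero. An irreducible symplectic manifold homeomorphic to $m(S^1\times S^3)\#n\SxS$ with $n>1$ satisfies $2e+3\sigma\geq0$ by \cite{taubes: gr}, which forces $n\geq m-1$. Our proof gives no explicit upper bound for $n_0$. In particular, it does not decide whether $S^2\times S^2$ or $\CP\#\CPb$ itself has the $\infty^2$-property. Exotic symplectic copies of these two manifolds are constructed in \cite{pencils}.
\end{rmk}

\end{document}
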